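\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Laz}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hilb}{\mathrm{Hilb}}

\begin{document}

\title[Smoothing rational and algebraic equivalence]{Smoothing rational and algebraic equivalence below the middle dimension}
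\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koll\'ar and Voisin proved that the Chow group of $d$-cycles on a smooth projective $n$-fold in characteristic zero is generated by smooth subvarieties when $2d<n$. We determine the relations among these generators.

We prove that, in the same range, rational and algebraic equivalence are generated by degenerations of a smooth subscheme to a normal crossing union of two smooth ones. When $2d+2<n$, they are generated by equivalences of smooth divisors on smooth subvarieties of dimension $d+1$.

We also extend any smooth subvariety to a flag of smooth subvarieties below the middle dimension, and show that the deformation theorem of Koll\'ar and Tian for curves has no literal analogue in higher dimension.
\end{abstract}

\maketitle

\section{Introduction}

The problem of smoothing algebraic cycles goes back to Borel and Haefliger \cite{BH}. In its form for Chow groups, it asks whether $\CH_d(X)$ is generated by smooth subvarieties when $X$ is a smooth projective variety of dimension $n$ in characteristic zero. Hironaka \cite{Hi} proved this for $2d<n$ and $d\le 3$, and Kleiman \cite{Kl} proved it with rational coefficients for $2d\le n+1$. Hartshorne, Rees and Thomas \cite{HRT} showed that it fails in general. Koll\'ar and Voisin \cite{KV} finally established it whenever $2d<n$. This bound cannot be replaced by $2d\le n$, by examples of Benoist \cite{Be}.

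All these results concern generators. The relations in $\CH_d(X)$ come from arbitrary subvarieties of dimension $d+1$, and both these subvarieties and their divisors may be very singular. Resolving the singularities produces smooth varieties that are no longer embedded in $X$. In differential topology this causes no difficulty, because Whitney's general position argument can be applied to a cobordism while its boundary is kept fixed. In algebraic geometry, the closest result is the theorem of Koll\'ar and Tian \cite{KT} for $d=1$. Over an algebraically closed field, it says that maps from nodal curves with algebraically equivalent images become deformation equivalent once a common curve is attached to them.

One is thus left with the second half of the smoothing problem: can the \emph{relations} among smooth subvarieties be smoothed as well? To our knowledge this was open for $d\geq 2$. Bertini's theorem does not even place a smooth $d$-fold on a smooth $(d+1)$-fold, since it guarantees smoothness of a general complete intersection through the $d$-fold only in dimension at least $2d$ (see \cite{AK}). In this paper we answer the question in the whole range of \cite{KV}, with integer coefficients, for both rational and algebraic equivalence.

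We work over a field $k$ of characteristic zero. Throughout, $X$ is a smooth projective geometrically connected $k$-scheme of dimension $n\ge 1$. A \emph{subvariety} is an integral closed subscheme. Other smooth schemes are equidimensional, but may be disconnected or empty. Let $\cS_d(X)$ be the free abelian group on the smooth $d$-dimensional subvarieties of $X$. For a smooth closed subscheme $Y$, we write $[Y]$ for the sum of its components. Let $\CH^{\alg}_d(X)$ be the Chow group modulo algebraic equivalence, defined by families over smooth projective connected curves with two rational points.

A \emph{double-point subscheme} of $X$ of dimension $d$ is a union $A\cup B$ of smooth $d$-dimensional closed subschemes whose scheme-theoretic intersection is a smooth divisor in each. Our main results are the following.

\begin{theorem}\label{thm:hilb}
Assume that $2d<n$.

\emph{(1)} The group $\CH_d(X)$ is the quotient of $\cS_d(X)$ by the relations
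\[
[Y]=[A]+[B],
\]
where $Y$ is a smooth subscheme, $A\cup B$ is a double-point subscheme, and these are the images of two rational points under a morphism $\P^1\to\Hilb(X)$.

\emph{(2)} If all smooth projective connected curves are allowed in place of $\P^1$, the quotient is $\CH^{\alg}_d(X)$.
\end{theorem}

With slightly more room, the relations take place on smooth subvarieties of $X$.

\begin{theorem}\label{thm:div}
Assume that $2d+2<n$.

\emph{(1)} The group $\CH_d(X)$ is the quotient of $\cS_d(X)$ by the relations $[Y]=[A]+[B]$, where $Y,A,B$ are smooth divisors meeting transversally on a smooth $(d+1)$-dimensional subvariety $W\subset X$, and $Y$ is linearly equivalent to $A+B$ on $W$.

\emph{(2)} If algebraic equivalence on $W$ is allowed in place of linear equivalence, the quotient is $\CH^{\alg}_d(X)$.
\end{theorem}

Both theorems rest on a substitute for tubular neighborhoods, which we call a projective spray. It has the following consequences.

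\begin{theorem}\label{thm:flag}
\emph{(1)} Every morphism $Y\to X$ from a smooth projective scheme factors as $Y\hookrightarrow T\to X$. Here $T$ is smooth and projective, $Y$ is a complete intersection of linearly equivalent divisors in $T$, and $T\to X$ is flat everywhere and smooth along $Y$.

\emph{(2)} Let $Y\subset X$ be a smooth subvariety of dimension $d$, and let $j\geq 0$ satisfy $2(d+j)<n$. There are smooth subvarieties $Y=Y_0\subset Y_1\subset\dots\subset Y_j$ of $X$ with $\dim Y_i=d+i$.
\end{theorem}

The proofs use two ideas from earlier work. The first, due to Koll\'ar and Voisin \cite{KV}, is that a general complete intersection of small dimension in a smooth variety flat over $X$ embeds in $X$. Blow-ups and zero loci of sections of vector bundles are also the tools by which they produce such varieties. What we add is a construction that is made once for all $Y$ and is smooth along $Y$. These two properties allow us to compare a subvariety with its own smoothing. The second idea is the presentation of algebraic cobordism by double-point relations, due to Levine and Pandharipande \cite{LP}, whose version for algebraic equivalence is due to Krishna and Park \cite{KP}.

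In \S\ref{sec:triples} we deduce from cobordism theory a presentation of the Chow groups by smooth varieties mapping to $X$. In \S\ref{sec:whitney} we define intersection products of line bundles with values in a quotient of $\cS_d(X)$. Projective sprays are constructed in \S\ref{sec:spray}, where Theorem \ref{thm:flag} is proved. Theorems \ref{thm:hilb} and \ref{thm:div} are proved in \S\ref{sec:proof}. In \S\ref{sec:examples} we show that several stronger statements are false, among them the literal extension of \cite{KT} to $d\geq 2$.

A \emph{general} section or flag is a $k$-point of a suitable dense open subset of its parameter space. Dimension counts are made over an algebraic closure $\bar k$, and a set of negative dimension is empty.

\section{Cobordism cycles and Chow groups}\label{sec:triples}

This section solves the easier version of our problem in which nothing is required to be embedded.

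\subsection{Triples}
Let $\cM_d(X)$ be the free abelian group on the isomorphism classes of morphisms $f\colon Y\to X$, with $Y$ smooth, projective and connected of dimension $d$. A disconnected $Y$ stands for the sum of its components. We regard $\cS_d(X)$ as the subgroup generated by the closed immersions. Let $\cl\colon\cM_d(X)\to\CH_d(X)$ send $f$ to $f_*[Y]$.

\begin{definition}
A \emph{triple of dimension $m$} over $X$ is a collection $\bW=(W\to X;Y,A,B)$. Here $W$ is smooth and projective of dimension $m$, and $Y,A,B$ are smooth divisors on $W$ whose sum is reduced and has strict normal crossings.

(1) The triple is \emph{linear} if $Y$ is linearly equivalent to $A+B$.

(2) It is \emph{fibred} if $Y$ and $A+B$ are the scheme-theoretic fibres, over two distinct rational points, of a morphism from $W$ to a smooth projective connected curve $C$.

(3) If $m=d+1$, its \emph{boundary} is $\partial\bW=[Y]-[A]-[B]\in\cM_d(X)$.
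\end{definition}

For a fibred triple, let $\P(\bW)\to X$ be the $\P^1$-bundle over $A\cap B$ associated with $\cO\oplus N$, where $N$ is the normal bundle of $A\cap B$ in $A$. Let $\omega^{\alg}_*(X)$ be the quotient of $\cM_*(X)$ by all the \emph{double-point relations} $\partial\bW+[\P(\bW)]$. Let $\omega_*(X)$ be the quotient by those with $C=\P^1$. Write $\Laz$ for the Lazard ring. We need the following results.

\begin{theorem}\label{thm:known}
\emph{(1)} \cite[Theorem 1]{LP} The natural map from $\omega_*$ to the algebraic cobordism $\Omega_*$ of Levine and Morel is an isomorphism.

\emph{(2)} \cite[Theorems 1.2.7, 4.5.1]{LM} The formal group law of $\Omega_*$ gives an isomorphism $\Laz\simeq\Omega_*(k)$, and $\cl$ induces $\Omega_*(X)\otimes_{\Laz}\Z\simeq\CH_*(X)$.

\emph{(3)} \cite[Theorem 1.1]{KP} The map $\cl$ induces $\omega^{\alg}_*(X)\otimes_{\Laz}\Z\simeq\CH^{\alg}_*(X)$.
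\end{theorem}

\subsection{A first presentation}

\begin{proposition}\label{prop:abstract}
The kernel of $\cl\colon\cM_d(X)\to\CH_d(X)$ is generated by the boundaries of linear triples. The kernel of $\cM_d(X)\to\CH^{\alg}_d(X)$ is generated by the boundaries of linear triples and of fibred triples.
\end{proposition}

\begin{proof}
Let $Q_*(X)$ be the quotient of $\cM_*(X)$ by the boundaries of linear triples, and define $Q_*(k)$ likewise. Products make $Q_*(k)$ a ring and $Q_*(X)$ a module over it. Clearly $\cl$ factors through $Q_*(X)$.

Let $\bW$ be a fibred triple. The blow-up of $A\times\P^1$ along $(A\cap B)\times 0$ has fibre $A$ over $1$ and fibre $A\cup\P(\bW)$ over $0$. Hence $[\P(\bW)]=0$ in $Q_*(X)$. A triple fibred over $\P^1$ is linear, so we obtain surjections $\omega_*(X)\to Q_*(X)$ and $\Laz\to Q_*(k)$ compatible with products.

Write the formal group law as $u+v+\sum_{i,j\ge1}a_{ij}u^iv^j$. For $b,c\geq1$, let $H\subset\P^b\times\P^c$ be a general divisor of bidegree $(1,1)$. Applying the formal group law to $\cO(1,0)\otimes\cO(0,1)$ gives
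\[
[H]-[\P^{b-1}\times\P^c]-[\P^b\times\P^{c-1}]
=\sum_{i=1}^b\sum_{j=1}^c a_{ij}[\P^{b-i}][\P^{c-j}]
\]
in $\Omega_*(k)$. The left side is the boundary of a linear triple. By induction on $b+c$, each $a_{bc}$ vanishes in $Q_*(k)$. These elements generate the kernel of $\Laz\to\Z$.

We therefore have a surjection $\CH_*(X)\simeq\omega_*(X)\otimes_{\Laz}\Z\to Q_*(X)$. Its composite with $\cl$ is the identity, which proves the first assertion. The second follows from the first, Theorem \ref{thm:known}(3), and the vanishing of $[\P(\bW)]$.
\end{proof}

\section{Whitney maps and intersection symbols}\label{sec:whitney}

We now single out the maps whose failure to be an embedding has at most the expected dimension. The aim of this section is to intersect line bundles on their sources, using only relations of the same kind.

\subsection{Whitney pairs}
Let $Z\to X$ be a morphism from a projective scheme. Let $\Lambda(Z)\subset\Hilb^2(Z_{\bar k})$ be the closed set of subschemes of length two that lie in a fibre. Its points are the pairs of distinct points with the same image and the tangent directions killed by the differential. The morphism is a closed immersion if and only if $\Lambda(Z)$ is empty.

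\begin{definition}\label{def:whitney}
Let $Z$ be smooth and projective of dimension $m$, with a morphism to $X$. Let $A\subset Z$ be a reduced strict normal crossing divisor. We call $(Z,A)$ a \emph{Whitney pair} if
\begin{equation}\label{eq:whitney}
\dim\{\zeta\in\Lambda(Z):\operatorname{length}(\zeta\cap A)\ge i\}\le 2m-n-i
\qquad(i=0,1,2).
\end{equation}
We call $Z$ \emph{Whitney} if $(Z,\emptyset)$ is a Whitney pair. A \emph{Whitney divisor} on $Z$ is a smooth divisor $A$ such that $(Z,A)$ is a Whitney pair. A triple $(W\to X;Y,A,B)$ is \emph{Whitney} if $(W,Y)$ and $(W,A+B)$ are Whitney pairs.
\end{definition}

A Whitney divisor is itself Whitney, by the case $i=2$. In a Whitney triple, $Y$, $A$ and $B$ are Whitney divisors. The next lemma is immediate from \eqref{eq:whitney}.

\begin{lemma}\label{lem:embed}
If $Z$ is Whitney and $2\dim Z<n$, then $Z\to X$ is a closed immersion. If $2d<n$ and $\bW$ is a Whitney triple of dimension $d+1$, then $Y\to X$ and $A\cup B\to X$ are closed immersions.
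\end{lemma}

\begin{lemma}\label{lem:bertini}
Let $(Z,A)$ be a Whitney pair. Let $B$ be a general member of a very ample linear system on $Z$, not necessarily complete. Then $(Z,A+B)$ and $(B,A\cap B)$ are Whitney pairs.
\end{lemma}

\begin{proof}
By Bertini's theorem, $B$ is smooth and $A+B$ is reduced with strict normal crossings. For a fixed $\zeta$ of length two and $0\le l\le2$, the members with $\operatorname{length}(\zeta\cap B)\ge l$ have codimension $l$ in the linear system. Counting the dimension of the incidence set, we find that for general $B$ the set
\[
\{\zeta\in\Lambda(Z):\operatorname{length}(\zeta\cap A)\ge i,\ \operatorname{length}(\zeta\cap B)\ge l\}
\]
has dimension at most $2m-n-i-l$. The case $l=2$ gives the second assertion. The first follows because the length of $\zeta\cap(A+B)$ is at most the sum of the lengths of $\zeta\cap A$ and $\zeta\cap B$.
\end{proof}

\subsection{The symbols}
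Assume in this subsection that $2d<n$. By Lemma \ref{lem:embed}, the boundary of a Whitney triple of dimension $d+1$ lies in $\cS_d(X)$. Let $\cC_d(X)$ be the quotient of $\cS_d(X)$ by the boundaries of linear Whitney triples. Let $\cF_d(X)\subset\cC_d(X)$ be the subgroup generated by the boundaries of fibred Whitney triples.

\begin{proposition}\label{prop:symbol}
To every Whitney morphism $f\colon Z\to X$ with $\dim Z=d+j$, $j\geq0$, one can attach a multilinear map
\[
\Pic(Z)^j\to\cC_d(X),\qquad (L_1,\dots,L_j)\mapsto\langle L_1,\dots,L_j\rangle_Z,
\]
with the following properties. Restrictions of line bundles are omitted from the notation.

\emph{(1)} If $j=0$, the symbol is $[Z]$.

\emph{(2)} If $j\ge1$ and $A$ is a Whitney divisor on $Z$, then
\[
\langle L_1,\dots,L_{j-1},\cO(A)\rangle_Z=\langle L_1,\dots,L_{j-1}\rangle_A.
\]

\emph{(3)} Let $\bW$ be a Whitney triple of dimension $d+j+1$, and let $\underline L\in\Pic(W)^j$. Then $\langle\underline L\rangle_Y-\langle\underline L\rangle_A-\langle\underline L\rangle_B$ is zero if $\bW$ is linear, and lies in $\cF_d(X)$ if $\bW$ is fibred.

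\emph{(4)} The symbol is invariant under isomorphisms over $X$ and additive over the components of $Z$. Its image in $\CH_d(X)$ is $f_*(c_1(L_1)\cdots c_1(L_j)\cap[Z])$.
\end{proposition}

\begin{proof}
We use induction on $j$, taking (1) as the definition for $j=0$. Suppose that multilinear symbols satisfying (1) and (2) have been defined with up to $j$ entries.

We first prove (3) and (4) for $j$. Every line bundle is a difference of very ample ones, so we may assume that the $L_i$ are very ample. By Lemma \ref{lem:bertini} and (2), the symbol is then the class of the subscheme obtained by cutting successively with general members of $|L_j|,\dots,|L_1|$. This gives (4).

For (3), cut $W$ in the same way. Apply Lemma \ref{lem:bertini} at each step to the pairs $(W,Y)$ and $(W,A+B)$, and apply Bertini's theorem to $Y+A+B$. We obtain a Whitney triple $\bW'=(W'\to X;Y',A',B')$ of dimension $d+1$, which is linear or fibred if $\bW$ is. The lemma also applies to the restricted linear systems on $Y$, $A$ and $B$. Thus (2) gives $\langle\underline L\rangle_Y=[Y']$, and likewise for $A$ and $B$. The expression in (3) is therefore $\partial\bW'$, which proves (3).

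Now let $Z$ be Whitney of dimension $d+j+1$. A Whitney divisor $A$ defines a multilinear map $\phi_A\colon\Pic(Z)^j\to\cC_d(X)$ by $\underline L\mapsto\langle\underline L\rangle_A$.

Let $H$ be very ample. By Lemma \ref{lem:bertini}, the system $|H|$ contains Whitney divisors. If $A$ and $A'$ are two of them and $Y\in|H|$ is general, then $(Z;Y,A,\emptyset)$ and $(Z;Y,A',\emptyset)$ are linear Whitney triples. By (3), $\phi_A=\phi_Y=\phi_{A'}$. Denote this common value by $\phi(H)$.

Next, let $A$ be any Whitney divisor, and suppose that $H$ and $H(A)$ are very ample. Choose a general $B\in|H|$, and then a general $Y\in|H(A)|$. We get a linear Whitney triple $(Z;Y,A,B)$, so
\begin{equation}\label{eq:additive}
\phi(H(A))=\phi_A+\phi(H).
\end{equation}
Taking $A$ very ample shows that $\phi$ is additive on very ample classes. It therefore extends to a homomorphism on $\Pic(Z)$. Now \eqref{eq:additive} gives $\phi(\cO(A))=\phi_A$ for every Whitney divisor $A$. The definition
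\[
\langle L_1,\dots,L_{j+1}\rangle_Z=\phi(L_{j+1})(L_1,\dots,L_j)
\]
is multilinear and satisfies (2). This completes the induction.
\end{proof}

\section{Projective sprays}\label{sec:spray}

In this section we construct a family of projective varieties over $X$ that moves each point of $X$ in all directions. The name, and the idea of composing several such families to reach all directions, are borrowed from Gromov's sprays in Oka theory \cite{Gr}. His sprays have vector spaces as fibres and exist only on special manifolds. Ours exist on every $X$.

\subsection{Flat correspondences}

\begin{definition}
A \emph{flat correspondence of rank $N$} consists of a smooth projective morphism $p\colon T\to X$ of relative dimension $N$ and a morphism $q\colon T\to X$, subject to the following condition. For each $x\in X(\bar k)$, the restriction $q_x$ of $q$ to $p^{-1}(x)$ has all fibres of dimension at most $N-n$.

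Given $f\colon W\to X$, we write $T_W=W\times_{f,X,p}T$. We always map $T_W$ to $X$ by $q$.
\end{definition}

The next lemma is a version for pairs of the dimension count in \cite{KV}.

\begin{lemma}\label{lem:pullback}
Let $T$ be a flat correspondence of rank $N$. Let $f\colon W\to X$ be any morphism from a smooth projective scheme of dimension $w$, and let $A\subset W$ be a reduced strict normal crossing divisor. Then $(T_W,T_A)$ is a Whitney pair.
\end{lemma}

\begin{proof}
Since $p$ is smooth, $T_W$ is smooth of dimension $w+N$, and $T_A$ is reduced with strict normal crossings.

Over a fixed $(u,u')\in W\times W$, the pairs of points of $T_W$ with the same image in $X$ form a set of dimension at most $2N-n$. The pairs $(u,u')$ with at least $i$ members in $A$ form a set of dimension at most $2w-i$. This proves \eqref{eq:whitney} for reduced $\zeta$.

Now fix a point $u\in W$ and a tangent vector $\nu$ at $u$, and put $x=f(u)$. By generic smoothness \cite[III.10.6]{Ha}, the locus where $dq_x$ has rank $\rho$ has image of dimension at most $\rho$. Hence this locus has dimension at most $\rho+N-n$. At each of its points, the lifts of $\nu$ killed by $dq$ form an affine space of dimension $N-\rho$, or there are none. So the tangent vectors of $T_W$ over $(u,\nu)$ killed by $dq$ form a set of dimension at most $2N-n$.

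The subscheme defined by a nonzero such vector meets $T_A$ only if $u\in A$. It lies in $T_A$ only if, in addition, $\nu$ is in the Zariski tangent space of $A$. These conditions confine $(u,\nu)$ to sets of dimension at most $2w-1$ and $2w-2$ respectively. For the second bound, note that the singular locus of $A$ has dimension at most $w-2$. This proves \eqref{eq:whitney} for nonreduced $\zeta$.
\end{proof}

\begin{definition}\label{def:spray}
A \emph{projective spray} on $X$ consists of a flat correspondence $(T,p,q)$ of rank $N\ge n$ for which $p$ has geometrically connected fibres, a section $\sigma$ of $p$, a line bundle $D$ on $T$, and a vector space $U$ of dimension $N$ with a linear map $U^\vee\to H^0(T,D)$. We require the following.

(S1) We have $q\circ\sigma=\mathrm{id}_X$, and $q_x$ is smooth at $\sigma(x)$ for all $x\in X(\bar k)$.

(S2) The base scheme of $U^\vee$ is $\sigma(X)$. We write $\mu\colon T\setminus\sigma(X)\to\P(U)$ for the resulting morphism to the space of lines in $U$.

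(S3) Let $Y\subset X$ be a smooth subvariety of dimension $d$. The $\zeta\in\Lambda(T_Y)$ that are disjoint from $\sigma(Y)$ and lie in a fibre of $\mu$ form a set of dimension at most $N+2d+1-n$.
\end{definition}

\begin{theorem}\label{thm:spray}
There exists a projective spray on $X$.
\end{theorem}

We begin with an elementary transformation of vector bundles.

\begin{lemma}\label{lem:extend}
Let $E$ be an effective Cartier divisor on a scheme $P$. Let $F$ be a vector bundle on $P$, and let $\tau\in H^0(E,F|_E)$. There is a vector bundle $G$ on $P$ of rank $\operatorname{rk}F+1$ with a section whose zero scheme is the zero scheme of $\tau$ in $E$.
\end{lemma}

\begin{proof}
Let $G$ be the kernel of
\[
F(E)\oplus\cO(E)\to F(E)|_E,\qquad (u,c)\mapsto u|_E-\tau\otimes c|_E.
\]
Locally, choose an equation $e$ of $E$ and a lift $\tilde\tau$ of $\tau$ to $F$. Then $G$ is the direct sum of $F\oplus0$ and the free module generated by $g=(\tilde\tau/e,1/e)$. The global section $(0,1)$ of $G$ equals $eg-(\tilde\tau,0)$. Its zero scheme is therefore defined by $e$ and $\tilde\tau$.
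\end{proof}

\subsection{Proof of Theorem \ref{thm:spray}}
Write $\Theta$ for the tangent bundle of $X$. Projective bundles parametrize lines.

\emph{Step 1: one direction.} Let $P$ be the blow-up of $X\times X\times\P^1$ along $\Delta_X\times0$. Let $E$ be the exceptional divisor, and let $\alpha,\beta\colon P\to X$ be the first two projections. The centre is a section of the first projection. Hence $\alpha$ is smooth of relative dimension $n+1$, and $\alpha^{-1}(x)$ is the blow-up of $X\times\P^1$ at $(x,0)$. We have $E=\P(\Theta\oplus\cO)$, with tautological subbundle $\cO_E(E)$.

Choose a line bundle $L$ such that $(\Theta\oplus\cO)\otimes L$ is globally generated. This bundle has rank greater than $n$, so a general section $v=(\xi,\eta)$ has no zeros. Such a section defines a subbundle $L^{-1}\subset\Theta\oplus\cO$ with quotient $Q$ of rank $n$. It thus defines a morphism $\sigma_v\colon X\to E$ with $\alpha\sigma_v=\beta\sigma_v=\mathrm{id}_X$.

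The image of $\sigma_v$ is the zero scheme of the natural map $\cO_E(E)\to\alpha^*Q|_E$. Apply Lemma \ref{lem:extend} with $F=\alpha^*Q(-E)$. We find that $\sigma_v(X)$ is the zero scheme of a section $s_v$ of a vector bundle $G_v$ of rank $n+1$ on $P$.

For the blow-up of a smooth point, the differential of the blow-down at the point corresponding to a tangent line $\ell$ has image $\ell$. Hence the image of the differential of $\beta|_{\alpha^{-1}(x)}$ at $\sigma_v(x)$ is spanned by $\xi(x)$, after trivializing $L$ at $x$.

\emph{Step 2: composition.} Choose nowhere vanishing sections $v_1,\dots,v_m$, with $m\ge n$, whose first components $\xi_i$ generate $\Theta\otimes L$. Put
\[
T'=\{(b_1,\dots,b_m)\in P^m:\ \beta(b_i)=\alpha(b_{i+1})\text{ for }1\le i<m\},
\]
and let $p'=\alpha(b_1)$ and $q'=\beta(b_m)$. The morphism $p'$ is a composite of base changes of $\alpha$. It is thus smooth and projective, with geometrically connected fibres of dimension $r=m(n+1)$. It has the section $\sigma'=(\sigma_{v_1},\dots,\sigma_{v_m})$, and $q'\sigma'=\mathrm{id}_X$. The image of $\sigma'$ is the zero scheme of the section $s=(s_{v_i})_i$ of the rank $r$ bundle $G=\bigoplus_i pr_i^*G_{v_i}$.

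Fix $x\in X(\bar k)$ and an index $i$. The morphism $\alpha^{-1}(x)\to p'^{-1}(x)$ given by
\[
b\mapsto\bigl(\sigma_{v_1}(x),\dots,\sigma_{v_{i-1}}(x),\,b,\,\sigma_{v_{i+1}}(\beta(b)),\dots,\sigma_{v_m}(\beta(b))\bigr)
\]
sends $\sigma_{v_i}(x)$ to $\sigma'(x)$, and its composite with $q'$ is $\beta$. So the image of $dq'_x$ at $\sigma'(x)$ contains every $\xi_i(x)$. Thus $q'_x$ is smooth at $\sigma'(x)$.

We claim that $T'$ is a flat correspondence of rank $r$. A point of the fibre of $q'_x$ over $y$ determines a sequence $x_0=x,x_1,\dots,x_m=y$, where $x_i=\beta(b_i)$. The fibres of $(\alpha,\beta)\colon P\to X\times X$ have dimension $n$ over the diagonal and dimension $1$ elsewhere. Consider the locus where $x_{i-1}=x_i$ for exactly $j$ indices. If $j<m$, its dimension is at most
\[
(m-j-1)n+jn+(m-j)=r-n-j.
\]
If $j=m$, its dimension is at most $mn=r-m\le r-n$. This proves the claim.

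\emph{Step 3: from a vector bundle to a linear system.} Choose an ample line bundle $H$ on $T'$ such that $U=H^0(T',G\otimes H)$ surjects, over $\bar k$, onto the sections of $G\otimes H$ on every subscheme of length at most two. Let $N=\dim U$, so that $N\ge r\geq n$. Let $K$ be the kernel of the surjection
\[
H\oplus(U\otimes\cO_{T'})\to G\otimes H,\qquad (h,a)\mapsto s\otimes h+a.
\]
Put $T=\P(K)$ and $D=\cO_T(1)$. Let $p,q$ be the composites of $T\to T'$ with $p',q'$. As $T\to T'$ is a projective bundle of relative dimension $N-r$, the scheme $T$ is a flat correspondence of rank $N$.

The projection $\cO_T(-1)\to U\otimes\cO_T$ gives a map $U^\vee\to H^0(T,D)$. Its base scheme is the intersection of $\P(K)$ with $\P(H\oplus 0)\simeq T'$, which is the zero scheme of $s$. It is therefore the image of a lift $\sigma$ of $\sigma'$. Conditions (S1) and (S2) follow.

It remains to check (S3). Let $\mathbb H$ be the total space of $H$ over $T'_Y$. For $a\neq0$ in $U_{\bar k}$, the fibre of $\mu$ over $[a]$ in $T_Y$ is the subscheme of $\mathbb H$ defined by $s\otimes h+a=0$. We count the pairs $(a,\zeta)$ such that $\zeta\subset\mathbb H$ has length two, satisfies this equation, and lies in a fibre over $X$. There are two cases.

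Suppose that $\zeta$ maps isomorphically onto a subscheme $\bar\zeta\subset T'_Y$. Then $\bar\zeta\in\Lambda(T'_Y)$, and this set has dimension at most $2d+2r-n$ by Lemma \ref{lem:pullback}. The lift $\zeta$ is a section of $H|_{\bar\zeta}$, which gives two more parameters. Since $T'_Y$ is a subscheme of $T'$, the equation imposes $2r$ independent conditions on $a$. These pairs have dimension at most $N+2d+2-n$.

Otherwise, $\zeta$ lies in the fibre of $\mathbb H$ over a point $t$. The affine-linear function $h\mapsto s(t)\otimes h+a(t)$ then vanishes identically, so $t\in\sigma'(Y)$ and $a(t)=0$. These pairs have dimension at most $d+2+N-r\le N+2d+2-n$.

Each subscheme in (S3) gives a one-dimensional family of pairs, by scaling $a$. This proves (S3) and the theorem.\hfill$\Box$

\subsection{Flags through a smooth subvariety}
Fix a projective spray for the rest of the paper. The next result plays the role of general position relative to a boundary.

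\begin{proposition}\label{prop:flag}
Let $Y\subset X$ be a smooth subvariety of dimension $d$. There are smooth closed subschemes
\[
\sigma(Y)=Y_0\subset Y_1\subset\dots\subset Y_N=T_Y
\]
such that $Y_{j-1}$ is a Whitney divisor on $Y_j$ with $\cO(Y_{j-1})\simeq D|_{Y_j}$, for $1\le j\le N$.
\end{proposition}

\begin{proof}
Take a general complete flag $0=U_0\subset\dots\subset U_N=U$. Let $Y_j\subset T_Y$ be the zero scheme of the sections in $U_j^\perp\subset U^\vee$. By (S2), a basis of $U^\vee$ cuts out the smooth subscheme $\sigma(Y)$, of codimension $N$. Hence $Y_j$ is smooth of dimension $d+j$ along $\sigma(Y)$. By Bertini's theorem, the same holds elsewhere.

We divide $\Lambda(T_Y)$ into three parts. For each part and each $j\geq1$, we count the conditions that a given $\zeta$ imposes on the flag.

\emph{Case 1: $\zeta$ is disjoint from $Y_0$ and is embedded by $\mu$.} By Lemma \ref{lem:pullback}, these $\zeta$ form a set of dimension at most $2d+2N-n$. The inclusion $\zeta\subset Y_j$ means that $\mu(\zeta)\subset\P(U_j)$. This is impossible for $j=1$, and imposes $2(N-j)$ conditions for $j\geq 2$. Meeting $Y_{j-1}$ imposes one more. For a general flag, the resulting sets have dimension at most $2(d+j)-n$ and $2(d+j)-n-1$.

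\emph{Case 2: $\zeta$ is disjoint from $Y_0$ and lies in a fibre of $\mu$.} The inclusion $\zeta\subset Y_j$ imposes $N-j$ conditions. Meeting $Y_{j-1}$ imposes one more, or is impossible. By (S3), the resulting sets have dimension at most $2d+j+1-n$ and $2d+j-n$. Since $j\ge1$, the bounds of Case 1 hold again.

\emph{Case 3: $\zeta$ meets $Y_0$.} As $q$ embeds $Y_0$, we have $\zeta\not\subset Y_0$. If $\zeta$ is reduced, it is determined by its point outside $Y_0$, which lies in $q^{-1}(Y)$. The fibres of $q$ on $T_Y$ have dimension at most $d+N-n$, so these $\zeta$ form a set of dimension at most $N+2d-n$. If $\zeta$ is nonreduced, it is a direction in the kernel of $dq$ at a point of $Y_0$. By (S1), these directions form a set of dimension at most $d+(d+N-n-1)$.

Since $\zeta$ is not contained in the base scheme, the inclusion $\zeta\subset Y_j$ imposes at least $N-j$ conditions. So the $\zeta\subset Y_j$ of this kind form a set of dimension at most $2d+j-n\le2(d+j)-n-1$.

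We have proved \eqref{eq:whitney} for $(Y_j,Y_{j-1})$ with $i=0,1$. For $j\geq2$, the case $i=2$ is the case $i=0$ for $Y_{j-1}$. For $j=1$, it holds because $\Lambda(Y_0)$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flag}]
For (1), use $q\colon T_Y\to X$ and the section $Y\to T_Y$ induced by $\sigma$. By (S2), this section is cut out by $N$ sections of $D$. By (S1), $q$ is smooth along it. Finally, $q$ is a morphism of smooth schemes whose fibres have dimension at most $\dim T_Y-n$, so it is flat.

For (2), the schemes $Y_i$ of Proposition \ref{prop:flag} embed in $X$ when $2(d+i)<n$, by Lemma \ref{lem:embed}. Take their connected components containing $Y$.
\end{proof}

\section{The presentations by smooth subvarieties}\label{sec:proof}

We now combine the symbols with the spray to construct an inverse of the cycle class map. Assume throughout this section that $2d<n$.

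\subsection{The comparison theorem}

\begin{theorem}\label{thm:comparison}
The map $\cl$ induces isomorphisms
\[
\cC_d(X)\simeq\CH_d(X),\qquad \cC_d(X)/\cF_d(X)\simeq\CH^{\alg}_d(X).
\]
\end{theorem}

\begin{proof}
Let $f\colon Y\to X$ be a morphism from a smooth projective scheme of dimension $d$. By Lemma \ref{lem:pullback}, $T_Y$ is Whitney of dimension $d+N$. Define
\[
S[f\colon Y\to X]=\langle D,\dots,D\rangle_{T_Y}\in\cC_d(X),
\]
with $N$ entries. By Proposition \ref{prop:symbol}(4), this gives a homomorphism $S\colon\cM_d(X)\to\cC_d(X)$. It has three properties.

(a) \emph{We have $\cl\circ S=\cl$.} By (S2), the class $c_1(D)^N\cap[T_Y]$ is that of the section $Y\subset T_Y$. On this section $q$ equals $f$. Now apply Proposition \ref{prop:symbol}(4).

(b) \emph{The element $S(\partial\bW)$ is zero if $\bW$ is a linear triple, and lies in $\cF_d(X)$ if $\bW$ is a fibred triple.} By Lemma \ref{lem:pullback}, $(T_W\to X;T_Y,T_A,T_B)$ is a Whitney triple. It is linear or fibred if $\bW$ is. Now apply Proposition \ref{prop:symbol}(3).

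(c) \emph{If $Y\subset X$ is a smooth subvariety, then $S[Y]=[Y]$.} Apply Proposition \ref{prop:symbol}(2) along the flag of Proposition \ref{prop:flag}:
\[
\langle D,\dots,D\rangle_{Y_N}=\dots=\langle D\rangle_{Y_1}=[Y_0]=[Y].
\]

By (b) and Proposition \ref{prop:abstract}, $S$ descends to a map $\CH_d(X)\to\cC_d(X)$. By (a) and (c), this map is inverse to $\cl$. In the same way, $S$ descends to a map $\CH^{\alg}_d(X)\to\cC_d(X)/\cF_d(X)$. The boundary of a fibred triple is algebraically trivial, so $\cl$ also descends to these quotients, and the two maps are again inverse to each other.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hilb}}
The fibres of a flat family of subschemes over $\P^1$ have rationally equivalent cycles. Over an arbitrary curve, they have algebraically equivalent cycles \cite[Chapter 10]{Fu}. So the stated relations hold in the Chow groups. By Theorem \ref{thm:comparison}, it remains to realize the boundary of a linear or fibred Whitney triple $\bW$ of dimension $d+1$ as one of them, over $\P^1$ in the linear case.

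Suppose that $\bW$ is linear. Choose sections $y,z$ of $\cO_W(Y)$ with divisors $Y$ and $A+B$. Let $C^\circ\subset\mathbb A^1$ be the open set of $t$ for which $ty+(1-t)z$ vanishes identically on no geometric component of $W$. It contains $0$ and $1$. The equation $ty+(1-t)z=0$ defines a relative Cartier divisor $\mathcal Y\subset W\times C^\circ$, whose fibres over these points are $A\cup B$ and $Y$.

Suppose that $\bW$ is fibred over $C$. Remove from $C$ the images of the components of $W$ that do not dominate it, and call the result $C^\circ$. The two marked points remain, since their fibres are divisors. Let $\mathcal Y$ be the inverse image of $C^\circ$ in $W$.

In both cases $\mathcal Y$ is flat and projective over $C^\circ$. By Lemma \ref{lem:embed}, the morphism $\mathcal Y\to X\times C^\circ$ is a closed immersion on the two marked fibres. Being proper, it is a closed immersion over an open neighborhood of the two marked points. The resulting morphism to $\Hilb(X)$ extends to the complete curve, because the components of the Hilbert scheme are projective.\hfill$\Box$

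\subsection{Proof of Theorem \ref{thm:div}}
The stated relations hold in the Chow groups by push-forward from $W$. Conversely, let $\bW$ be a Whitney triple of dimension $d+1$. As $2(d+1)<n$, the morphism $W\to X$ is a closed immersion by Lemma \ref{lem:embed}. On each component of $W$, the divisors $Y$ and $A+B$ are linearly equivalent if $\bW$ is linear, and algebraically equivalent if $\bW$ is fibred. Now apply Theorem \ref{thm:comparison}.\hfill$\Box$

\section{Examples and a question on the range}\label{sec:examples}

In this section $k=\mathbb C$. We examine three natural attempts to strengthen our results.

\subsection{Attaching a common subscheme}
Theorem \ref{thm:hilb} expresses an equivalence as a sum of elementary ones. By analogy with \cite{KT}, one might hope for more: that two equivalent subvarieties deform to each other once a common subscheme is attached. This fails in every dimension greater than one.

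\begin{proposition}\label{prop:counter}
Let $d\ge2$ and $n>2d$. There are smooth $d$-dimensional subvarieties $Y_1,Y_2\subset\P^n$ of the same degree with the following property. For every closed subscheme $R$ containing neither of them, $Y_1\cup R$ and $Y_2\cup R$ have different Hilbert polynomials.
\end{proposition}

\begin{proof}
Choose $e\in\{1,2\}$ with $d+e$ odd, and put $\delta=2^{d-1}e$. Let $Y_1$ be a smooth hypersurface of degree $e$ in $\P^{d+1}$, embedded in $\P^n$ by $n+1$ general quadrics. Its degree is $2\delta$. Let $Y_2$ be a very general hypersurface of degree $2\delta$ in a linear subspace $\P^{d+1}\subset\P^n$. By the Lefschetz and Noether--Lefschetz theorems, the Picard group of each $Y_i$ comes from its $\P^{d+1}$. Hence every divisor on either variety has degree divisible by $\delta$ in $\P^n$.

For a closed subscheme $Z\subset\P^n$, let $c(Z)$ be the coefficient of $t^{d-1}/(d-1)!$ in its Hilbert polynomial. By Riemann--Roch, $c(Y_i)=-\frac12K_{Y_i}\cdot H^{d-1}$, where $H$ is the hyperplane class. Thus
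\[
c(Y_1)=\tfrac12(d+2-e)\delta\notin\delta\Z,\qquad c(Y_2)=(d+2-2\delta)\delta\in\delta\Z.
\]
On the other hand,
\[
c(Y_i\cup R)=c(Y_i)+c(R)-c(Y_i\cap R).
\]
Here $c(Y_i\cap R)$ is the degree of an effective or zero divisor on $Y_i$, so it lies in $\delta\Z$. It follows that $c(Y_1\cup R)\ne c(Y_2\cup R)$.
\end{proof}

The same computation applies to a projective scheme $R$ that merely maps to $\P^n$ and is glued to each $Y_i$ along a proper closed subscheme of $Y_i$.

\subsection{Smooth total spaces}
In Theorem \ref{thm:hilb}(1), the total space of the family cannot be required to be smooth along $A\cup B$. Take $d=2$ and $X=\P^5$. Given a family with this property, we may resolve its singularities away from the two marked fibres and apply the double-point relation in $\Omega_2(\mathbb C)$. A ruled surface has signature zero, so
\[
\operatorname{sign}(Y)=\operatorname{sign}(A)+\operatorname{sign}(B).
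\]
If such relations sufficed, the signature would define a homomorphism on $\CH_2(\P^5)$. But a smooth quadric surface has signature $0$, while its class is twice that of a plane, which has signature $1$.

\subsection{The range in Theorem \ref{thm:div}}
Theorem \ref{thm:div}(2) does not extend to $n=2d+1$. Let $X$ be a smooth cubic threefold and let $d=1$. Every smooth surface $W\subset X$ is ample, so $H^1(W,\cO_W)=0$. Algebraically equivalent divisors on $W$ are therefore linearly equivalent. However, algebraic and rational equivalence of curves on $X$ differ, since the Abel--Jacobi map is nonconstant on the connected family of lines \cite{CG}.

Our argument leaves the intermediate case undecided, because a Whitney map may then have finitely many double points.

\begin{question}
Does Theorem \ref{thm:div} hold when $n=2d+2$?
\end{question}

\end{document}
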